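\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sech{\operatorname{sech}}
\def\BJ{{\cal J}}

\title{Sharp rates for rational approximation on domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best possible convergence rate is found for rational approximation of functions with branch points at the corners of a planar domain, convex or not. If the exterior angles are $\gamma_k\pi$ and the singular exponents are $\alpha_k$, the minimax error of degree $n$ lies between two constant multiples of $e^{-\kappa\sqrt n}$, where $\kappa=\pi\sqrt2\,(\sum 1/(\alpha_k\gamma_k))^{-1/2}$. The same holds for the real part. This settles the rate for Dirichlet problems on polygons with continuous piecewise analytic data, and shows that preassigned ``lightning'' poles come within a constant factor of the best free poles. Under the weaker H\"older hypothesis of Gopal and Trefethen, the best constant in the exponent is $\kappa/\sqrt2$. For $z^\alpha$ on a domain with an analytic corner we also find the limit of $e^{\kappa\sqrt n}$ times the error, a planar counterpart of Stahl's theorem. For general functions this limit need not exist.
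\end{abstract}

\section{Introduction}
Newman's discovery in 1964 that rational functions of degree $n$ approximate $|x|$ with error $O(\exp(-C\sqrt n))$~\cite{newman} raised the question of the true rate, and on an interval the answer is now complete. Vyacheslavov found the exact order for $|x|$~\cite{vya}, and Stahl~\cite{stahl} proved that the minimax error for $x^\alpha$ on $[0,1]$, for noninteger $\alpha>0$, is asymptotic to
\begin{equation}
4^{1+\alpha}|\sin\pi\alpha|\,e^{-2\pi\sqrt{\alpha n}}.
\label{stahl}
\end{equation}

Gopal and Trefethen~\cite{gt} turned Newman's effect into a numerical method for the problem
\begin{equation}
\Delta u=0 \hbox{ in }\Omega,\qquad u=h\hbox{ on }\Gamma=\partial\Omega,
\label{dirichlet}
\end{equation}
where $\Omega$ is a planar domain with corners. Their lightning solver seeks $u\approx\Re r$ with
\begin{equation}
r(z)=\sum_j \frac{c_j}{z-z_j}+p(z),
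\label{form}
\end{equation}
where $p$ is a polynomial and the poles $z_j$ are fixed in advance and cluster at the corners. Their main theorem~\cite[Thm.~2.3]{gt} concerns a convex polygon and a function $f$ that continues analytically to a slit disk at each corner and is H\"older continuous at the corner. It gives an error $O(\exp(-C\sqrt n))$ for some unspecified $C>0$. Later work removed convexity and gave explicit upper bounds for singularities such as $z^\alpha$ and $z^\alpha\log z$~\cite{hht,xxyz,xy,xz}. These bounds concern particular families of poles, and they leave open how well an arbitrary rational function can do.

Here we answer that question. For $f$ analytic in $\Omega$, let
\[
E_n(f)=\inf_r\|f-r\|,\qquad H_n(f)=\inf_r\|\Re f-\Re r\|,
\]
where $\|\cdot\|$ is the supremum norm on $\Omega$ and $r$ ranges over rational functions of degree at most $n$ with no poles in $\overline\Omega$. Suppose $f$ has a singularity of exponent $\alpha_k$ at a corner $w_k$ of exterior angle $\gamma_k\pi$, $1\le k\le m$, and define
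\begin{equation}
\kappa=\pi\sqrt2\,\Bigl(\sum_{k=1}^m\frac1{\alpha_k\gamma_k}\Bigr)^{-1/2}.
\label{kappa}
\end{equation}
Our main result is that for singularities of power type,
\begin{equation}
c\,e^{-\kappa\sqrt n}\le H_n(f)\le E_n(f)\le C e^{-\kappa\sqrt n}
\label{main}
\end{equation}
with constants $c,C>0$, and that the upper bound is attained in the form (\ref{form}). If only the H\"older hypothesis of~\cite{gt} is assumed, then $E_n(f)=O(e^{-\kappa\sqrt{n/2}})$, and this constant too is the best possible.

Section~2 proves the upper bounds and Section~3 the lower bounds. Section~4 shows that (\ref{main}) applies to (\ref{dirichlet}) on any polygon with continuous piecewise analytic data and a singular corner. Section~5 asks whether $e^{\kappa\sqrt n}E_n(f)$ converges. For $f=z^\alpha$ it does, to the limit $2|\sin\pi\alpha|\Lambda^\alpha$, where $\Lambda$ is an explicit conformal quantity of $\Omega$; for general $f$ it need not. Examples follow in Section~6, and the relation to earlier work is described in the final section.

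\section{Convergence theorems}
In this section we show that the two rates are achievable. We treat a single corner first and then add the corners together.

In Sections 2 and 3, $\Omega$ is a bounded Jordan domain, and $\Gamma$ consists of finitely many closed $C^2$ arcs meeting at interior angles $\beta_k\pi\in(0,2\pi)$. We write $\gamma_k=2-\beta_k$, and $D$ is the exterior of $\Gamma$, including $\infty$. The letters $c,C$ denote positive constants independent of the degree, $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Three classical facts will be used.

{\em Bernstein--Walsh}~\cite[chap.~4]{walsh}. Let $K$ be $\overline\Omega$ or a finite union of disjoint closed disks. A function analytic and bounded by $1$ in a fixed neighborhood of $K$ can be approximated on $K$ by polynomials of degree $d$ with error at most $Ce^{-cd}$. A polynomial of degree $d$ bounded by $1$ on $K$ is at most $e^{Cd}$ on $\Gamma$.

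{\em Warschawski}~\cite[Thms.~3.5 and 3.9]{pomm}. Let $\psi$ map the unit disk conformally onto a Jordan domain with a $C^2$ corner of angle $\lambda\pi$ at $\psi(\zeta_0)$; the value $\lambda=1$ is allowed. Then $(\psi(\zeta)-\psi(\zeta_0))/(\zeta-\zeta_0)^\lambda$ and $\psi'(\zeta)/(\zeta-\zeta_0)^{\lambda-1}$ have finite nonzero limits at $\zeta_0$.

{\em Faber polynomials}~\cite[chap.~I, \S6]{gaier}. Let $\Phi$ map $D$ conformally onto $|\zeta|>1$ with $\Phi(\infty)=\infty$. Since $\Gamma$ has bounded rotation, the Faber polynomials $P_d$ satisfy $\|P_d\|\le C$, and hence $|P_d-\Phi^d|\le C$ in $D$.

\smallskip
Near $w_k$ we use the coordinate $t$ obtained by translating and rotating $z$ so that the exterior bisector is $t>0$. Call $f$ {\em admissible} if it is analytic in $\Omega$ and across the interior of each arc, and continues to a bounded analytic function in a disk about each corner slit along that bisector. Let
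\[
J_k(t)=f(t+i0)-f(t-i0)
\]
be the jump across the slit. Where the jump vanishes, $f$ is analytic. We let $w_1,\dots,w_m$ be the remaining corners and assume $m\ge1$. Given exponents $\alpha_k>0$, there are two hypotheses, each imposed for all $k$.

\smallskip
(A) $J_k(t)=O(t^{\alpha_k})$ for $t>0$.

(B) $J_k$ is analytic for small $|t|$ in a sector $|\arg t|<\varphi_k$ with $\varphi_k>\gamma_k\pi/2$, and $J_k(t)\sim b_kt^{\alpha_k}$ as $t\to0$ in this sector, with $b_k\ne0$.
\smallskip

\noindent The hypothesis $f(z)-f(w_k)=O(|z-w_k|^\delta)$ of~\cite{gt} implies (A) with $\alpha_k=\delta$. Hypothesis (B) holds, for example, for $t^\alpha$ with noninteger $\alpha$ and for $t^\alpha\log t$ with integer $\alpha$.

Fix a small $\rho>0$. As in~\cite{gt}, Cauchy's formula gives
\begin{equation}
f=g+\sum_{k=1}^mf_k,\qquad f_k=\frac1{2\pi i}\int_0^{2\rho}\frac{J_k(v)}{v-t}\,dv,
\label{split}
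\end{equation}
with $g$ analytic in a neighborhood of $\overline\Omega$. Also $f-f_k$ is analytic for $|t|<2\rho$.

Now consider one corner and drop its index from $\alpha,\gamma,J$. For a large integer $n$ and $\nu\in\{-1,0,1\}$, set
\begin{equation}
\begin{gathered}
a=\alpha\gamma,\qquad X=\pi\sqrt{2n/a},\qquad \theta=\frac{as^2}{2\pi},\qquad q=e^{2i\theta},\\
s=x+iy=X+\gamma^{-1}\log(t/\rho)+\nu(\sqrt t-\sqrt\rho\,).
\end{gathered}
\label{chart}
\end{equation}
The term with $\nu$ serves to absorb the curvature of the sides. Fix $\eta\in(0,\frac12)$ such that $\gamma(\pi/2+2\eta)$ is less than $\pi$, and less than $\varphi_k$ under (B). For small $\rho$, the map $t\mapsto s$ is conformal on the sector $0<|t|<4\rho$, $|\arg t|<\gamma(\pi/2+2\eta)$, with
\[
|t|^\alpha\asymp e^{-aX+ax},\qquad |dt|\asymp|t|\,|ds|.
\]
The two sides of the corner become curves of small slope on which
\[
|y|=\pi/2+\nu|t|^{1/2}\sin(\gamma\pi/4)+O(|t|).
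\]
So on the sides $|y|$ is within $\eta/2$ of $\pi/2$. Moreover $|y|\ge\pi/2$ if $\nu=1$, $|y|\le\pi/2$ if $\nu=-1$, and $|y|=\pi/2$ if $\nu=0$ and the sides are straight.

Define $s_0,s_1>0$ by $\theta(s_0)=\pi/4$ and $\theta(s_1)=n\pi+\pi/4$, so that $s_1=X+O(1/X)$. Let $V$ be the region of the $t$-plane corresponding to the rectangle $s_0<x<s_1$, $|y|<\pi/2+\eta$. We define a function $R$ on $V$, which will be the main part of the error, in three cases:
\begin{align*}
\hbox{(A)}\quad&R=\frac1{2\pi i\sin2\theta(s)}\int_{s_0+1}^{s_1-1}J(t(v))\sin2\theta(v)\,\frac{e^{-(s-v)^2}}{v-s}\,dv;\\
\hbox{(B)}\quad&R=Jq/(q-1)\ \hbox{ for }y>0,\qquad R=J/(q-1)\ \hbox{ for }y<0;\\
\hbox{(C)}\quad&R=t^\alpha q\ \hbox{ for }y>0,\qquad R=-t^\alpha/q\ \hbox{ for }y<0.
\end{align*}
The first two go with the hypotheses of the same names. The third is an example needed in Section~3. In that case we define $J=2t^\alpha\cos2\theta$ for $s_0\le s\le s_1$, $J=0$ otherwise, and $f_k$ by (\ref{split}).

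\smallskip
\begin{lemma}\label{corner}
\underline{Approximation at one corner}.
There is a rational function $r$, zero at $\infty$, with the following properties. Its poles are simple and lie at points of the slit where $\theta=\pi j/2$, $1\le j\le2n$, in case {\rm(A)} and where $\theta=\pi j$, $1\le j\le n$, in case {\rm(B)}. In case {\rm(C)}, $r=0$.

{\rm(i)} In cases {\rm(A)} and {\rm(B)}, let $\nu=1$, or let $\nu=0$ and the sides be straight. Then $\|f_k-r-p\|\lesssim e^{-aX}$ for some polynomial $p$ of degree $O(X)$.

{\rm(ii)} In cases {\rm(B)} and {\rm(C)}, let $\nu=-1$. Then $r$ has residues $O(1)$, and there is a function $g_k$, analytic and $O(1)$ for $|t|\le\rho/2$, such that
\[
f_k-r-g_k=R+O(e^{-aX-cx})
\]
on the parts of the two sides where $x\ge s_0+1$ and $|t|\le\rho/4$.
\end{lemma}

\smallskip
\begin{proof}
We have $2|\Im\theta|=2ax|y|/\pi$, and on the vertical sides of the rectangle $\theta$ stays at distance at least $c$ from the multiples of $\pi/2$. Hence in all three cases
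\begin{equation}
|R|\lesssim e^{-aX}\exp\bigl(ax(1-2|y|/\pi)\bigr)
\label{Rbound}
\end{equation}
on the vertical sides, and also for $1\le|y|\le\pi/2+\eta$, $s_0/2\le x\le s_1+1/X$. In case (A) we use here that $|v-s|\ge1$, so that the integral is $O(e^{-aX+ax})$.

In cases (B) and (C), $R$ has the jump $J$ across the slit and the poles listed in the lemma. Let $-r$ be the sum of its principal parts in the variable $t$. The residues are $J\,(dt/ds)/(2i\theta'(s))=O(1)$ in case (B). Cauchy's formula on $V$ gives, for $z\in\Gamma\setminus\partial V$ written in the local coordinate,
\begin{equation}
f_k(z)-r(z)=1_V(z)R(z)-\frac1{2\pi i}\int_{\partial V}\frac{R(t)}{t-z}\,dt+I_0(z)+I_1(z).
\label{cauchy}
\end{equation}
Here $1_V$ is the indicator function of $V$, and $I_0$, $I_1$ are the parts of the integral $f_k$ with $s<s_0$ and $s>s_1$. In case (A), apply the residue theorem for each fixed $v$ and then integrate over $v$. The pole at $s=v$ produces the integrand of $f_k$, so (\ref{cauchy}) holds again, with $I_0$, $I_1$ taken over $s<s_0+1$ and $s>s_1-1$.

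Put $\xi=X+\gamma^{-1}\log(|z|/\rho)$, which is $\Re s(z)+O(1)$ near the corner. For $t$ on the slit or on a horizontal side of the rectangle, $|t-z|\gtrsim|t|+|z|$, and so
\[
|dt|/|t-z|\lesssim\min(1,e^{\gamma(x-\xi)})\,dx.
\]
On the horizontal sides, (\ref{Rbound}) gives $|R|\lesssim e^{-aX-2a\eta x/\pi}$. Thus these sides and $I_0$ contribute
\begin{equation}
O\bigl(e^{-aX}\min(1,e^{-c\xi})\bigr).
\label{small}
\end{equation}
The left side has bounded length in $s$ and $|R|\lesssim e^{-aX}$ on it, so it also contributes (\ref{small}), unless $z$ is close to a point where it crosses $\Gamma$. In that event we indent it there by a semicircle of small fixed radius in $s$. The identity (\ref{cauchy}) persists and the same bound follows. Taking $g_k$ to be the sum of $I_1$ and the contribution of the right side, we obtain (ii).

For (i), note that $|y|\ge\pi/2$ on $\Gamma\cap V$, so $1_VR=O(e^{-aX})$ on $\Gamma$. By the Bernstein--Walsh theorem, $I_1$ is within $e^{-aX}$ of a polynomial of degree $O(X)$. It remains to treat the right side, which crosses $\Gamma$ transversally at two points. Let $\delta$ be the distance along it to the nearer crossing, so that $|t-z|\gtrsim\delta$. By (\ref{Rbound}),
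\[
|R|\lesssim e^{-aX}e^{-cX\delta}\hbox{ in }\Omega,\qquad |R|\lesssim e^{-aX}e^{C_1X\delta}\hbox{ in }D.
\]
The portion $\delta\le1/X$ contributes $O(e^{-aX})$, after an indentation of radius $1/(2X)$ if $z$ is within $1/(4X)$ of the crossing. The rest of the portion in $\Omega$ contributes at most a multiple of $e^{-aX}\int_{1/X}^\infty e^{-cX\delta}\,d\delta/\delta=O(e^{-aX})$.

On the rest of the portion in $D$ we have $\log|\Phi(t)|\ge c\delta$. If $d$ is a sufficiently large multiple of $X$, it follows that $|P_d(t)|\ge\frac12e^{(C_1+1)X\delta}$ there. Now $1/(t-z)$ differs from $P_d(z)/(P_d(t)(t-z))$ by a polynomial in $z$ of degree less than $d$. So this portion contributes a fixed polynomial, plus at most a multiple of $e^{-aX}\int_{1/X}^\infty e^{-X\delta}\,d\delta/\delta=O(e^{-aX})$. This proves the bound on $\Gamma$, and the maximum principle gives it on $\Omega$.
\end{proof}

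\smallskip
To pass to the global problem, we give each corner just enough poles to reach a common accuracy $e^{-L}$. With $a_k=\alpha_k\gamma_k$, take
\begin{equation}
n_k=\Bigl\lceil\frac{L^2}{2\pi^2a_k}\Bigr\rceil,\qquad\hbox{so that}\quad a_kX_k=L+O(1/L),\quad N:=\sum_kn_k=\frac{L^2}{\kappa^2}+O(1).
\label{alloc}
\end{equation}

\begin{theorem}\label{upper}
Let $f$ be admissible. Then
\[
E_n(f)=O(e^{-\kappa\sqrt{n/2}})\ \hbox{ under {\rm(A)}},\qquad E_n(f)=O(e^{-\kappa\sqrt n})\ \hbox{ under {\rm(B)}}.
\]
Both bounds are attained in the form $(\ref{form})$, with $\deg p=O(\sqrt n)$ and with $N_k=\kappa^2n/(2\pi^2\alpha_k\gamma_k)+O(\sqrt n)$ poles on the exterior bisector at $w_k$. If the sides at $w_k$ are straight, the distances of these poles from $w_k$ are
\begin{equation}
\rho\exp\bigl(-\sigma_k(\sqrt{N_k}-\sqrt j\,)\bigr),\qquad1\le j\le N_k,
\label{tapered}
\end{equation}
where $\sigma_k=\pi\sqrt{\gamma_k/\alpha_k}$ under {\rm(A)} and $\sigma_k=\pi\sqrt{2\gamma_k/\alpha_k}$ under {\rm(B)}. For curved sides the distances are changed by factors $1+O(\sqrt\rho\,)$.
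\end{theorem}

\smallskip
\begin{proof}
Apply Lemma~\ref{corner}(i) at each corner with $n_k$ from (\ref{alloc}), and approximate $g$ in (\ref{split}) to accuracy $e^{-L}$ by a polynomial of degree $O(L)$. The sum has error $O(e^{-L})$. Its degree is $2N+O(L)$ under (A) and $N+O(L)$ under (B). This is at most $n$ if $L=\kappa\sqrt{n/2}-C$ or $L=\kappa\sqrt n-C$, respectively. The pole locations follow from (\ref{chart}).
\end{proof}

\smallskip
Formula (\ref{tapered}) is the tapered clustering used in the computations of~\cite{gt}.

\section{Converse theorems}
We now show that Theorem~\ref{upper} cannot be improved, wherever the poles are put. The error in Lemma~\ref{corner} winds about the origin roughly twice for each pole. If it were nearly circular on all of $\Gamma$, Rouch\'e's theorem would rule out a much better approximation~\cite{circ}. It is not, so we need a version of that argument that uses only part of $\Gamma$.

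It is convenient to admit more competitors. Let $\mu_n(f)$ be the infimum of $\sup_\Gamma|f-M|$ over functions $M$ meromorphic in $D$, with at most $n$ poles there, and continuous up to $\Gamma$. Then $\mu_n\le E_n$.

Map the unit disk conformally onto $D$, and use the angle $\phi$ on the circle as a parameter on $\Gamma$. For a smooth $\chi:\Gamma\to[0,1]$, extended harmonically to the disk, put
\[
\|\chi\|_*=\int_0^{2\pi}\bigl(|\partial_r\chi|+|\partial_\phi\chi|\bigr)\,d\phi,
\]
where $\partial_r$ is the radial derivative. Fix a smooth even $\chi_0$ with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We call $\chi_0((\phi-\phi_0)/\delta)$ a {\em bump} of width $\delta\le1$. Its radial derivative is the conjugate function of a mean-zero function and is $O(\delta/(\delta^2+|\phi-\phi_0|^2))$. So bumps of all widths have $\|\chi\|_*\le C$.

Suppose the support of $\chi$ is a finite union of proper arcs, on which $R$ is continuous and nonzero. Orienting $\Gamma$ positively about $\Omega$, we define the weighted winding number
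\[
W(\chi,R)=\frac1{2\pi}\int_\Gamma\chi\,d\arg R=-\frac1{2\pi}\int_\Gamma\arg R\;d\chi .
\]

\begin{lemma}\label{rouche}
\underline{Rouch\'e's theorem with a cutoff}.
Let\/ $\Gamma$ be any Jordan curve and $f$ continuous on it. Let $M$ be meromorphic in $D$ with $N$ poles and continuous up to $\Gamma$. Suppose $R=f-M$ satisfies $|R|\ge\varepsilon$ on the support of $\chi$ and $|R|\le A\varepsilon$ on $\Gamma$. If $\mu_n(f)<(1-\tau)\varepsilon$ with $0<\tau<1$, then
\[
n+N\ge W(\chi,R)-\|\chi\|_*\bigl(1+\log(2A/\tau)\bigr).
\]
\end{lemma}

\begin{proof}
Choose $\widetilde M$ with at most $n$ poles and $|f-\widetilde M|<(1-\tau)\varepsilon$ on $\Gamma$. Then $Q=(\widetilde M-M)/\varepsilon$ has at most $n+N$ poles. With $\ell=\log(2A/\tau)$, we have $\log|Q|\le\ell$ on $\Gamma$. On the support of $\chi$ we have $|\log|Q||\le\ell$ and $|\arg Q-\arg R|<\pi/2$.

Work in the disk. After a slight dilation we may assume that $Q$ is analytic and nonzero on the circle. The positive direction about $\Omega$ is that of decreasing $\phi$, so Green's formula for $\chi$ and $\log|Q|$ gives
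\[
W(\chi,Q)=\sum_{\rm poles}\chi-\sum_{\rm zeros}\chi-\frac1{2\pi}\int_0^{2\pi}\log|Q|\;\partial_r\chi\,d\phi .
\]
Off its support, $\chi$ takes its minimum, so $\partial_r\chi\le0$ and only the upper bound for $\log|Q|$ is needed there. Hence $W(\chi,Q)\le n+N+\ell\|\chi\|_*$. Finally, $|W(\chi,Q)-W(\chi,R)|\le\|\chi\|_*/4$.
\end{proof}

\smallskip
The next lemma carries lower bounds over to real parts with the loss of only a constant factor.

\smallskip
\begin{lemma}\label{bmo}
If $f$ is analytic in $\Omega$ and continuous on $\overline\Omega$, then $\mu_n(f)\le CH_n(f)$, where $C$ depends only on $\Omega$.
\end{lemma}

\smallskip
\begin{proof}
Let $F=f-r$ with $\deg r\le n$ and $\|\Re F\|=\varepsilon$. Let $\psi_1,\psi_2$ map the disk conformally onto $\Omega,D$. The conjugate of a bounded function is in BMO, so $F\circ\psi_1$ has BMO norm $O(\varepsilon)$ on the circle. By Warschawski's theorem, the derivative of the circle homeomorphism $\psi_2^{-1}\circ\psi_1$ is comparable in modulus to $\prod_k|\zeta-\zeta_k|^{\beta_k/\gamma_k-1}$, where $\zeta_k$ runs over the preimages of all corners. The exponents exceed $-1$, so this weight satisfies a reverse H\"older inequality. Together with the John--Nirenberg inequality, this shows that $F\circ\psi_2$ also has BMO norm $O(\varepsilon)$; this is the easy half of Jones's theorem~\cite{jones}.

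The distance of a continuous function from the disk algebra equals its distance from $H^\infty$, and by Fefferman's theorem this is at most a constant times its BMO norm~\cite[chaps.~IV and VI]{garnett}. So there is a function $G$, analytic in $D$ and continuous up to $\Gamma$, with $|F-G|\le C\varepsilon$ on $\Gamma$. Take $M=r+G$.
\end{proof}

\smallskip
\begin{theorem}\label{order}
If $f$ is admissible and satisfies {\rm(B)}, then
\[
E_n(f)\asymp H_n(f)\asymp\mu_n(f)\asymp e^{-\kappa\sqrt n}.
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{upper} and Lemma~\ref{bmo}, it is enough to bound $\mu_n$ from below. Apply Lemma~\ref{corner}(ii) at each corner with $n_k$ from (\ref{alloc}), obtaining $r_k$, $g_k$, $R_k$. In the disk $|t|\le\rho/2$ about $w_k$, the function $f-f_k+g_k-\sum_{l\ne k}r_l$ is analytic and $O(L^2)$. By the Bernstein--Walsh theorem, a single polynomial $p$ of degree $O(L)$ approximates these $m$ functions to within $e^{-2L}$ on the respective disks $U_k=\{|t|\le\rho/4\}$.

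Set $M=p+\sum r_k$. This has $N+O(L)$ poles, all at distance at least $e^{-CL}$ from $\Gamma$, and $|f-M|\le e^{CL}$ on $\Gamma$. On the two sides in $U_k$, for $x\ge s_0+1$,
\[
f-M=R_k+O(e^{-L-cx})+O(e^{-2L}).
\]
There $|y|\le\pi/2$ and $|J_k|\asymp|t|^{\alpha_k}$, so $|R_k|\gtrsim e^{-L}$. Hence there is a constant $x_*$ such that, on these sides for $x\ge x_*$,
\begin{equation}
|f-M|\ge c\,e^{-L},\qquad\arg(f-M)=\pm a_kx^2/\pi+O(1),
\label{circular}
\end{equation}
the sign being that of $y$. In the positive direction along $\Gamma$, $x$ decreases on the side $y<0$ and increases on the side $y>0$. So the main term of the argument increases on both.

By Warschawski's theorem, $x=X_k+\log|\phi-\phi_k|+O(1)$ on the sides, where $\phi_k$ corresponds to $w_k$. Let $\chi_k$ be a bump at $\phi_k$ of small fixed width, minus a bump at $\phi_k$ of width $Ce^{-X_k}$. For large $C$ it is supported where (\ref{circular}) holds, and it varies only where $x=O(1)$ or $x=X_k-O(1)$. Therefore
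\[
W(\chi_k,f-M)=a_kX_k^2/\pi^2+O(L)=2n_k+O(L).
\]
Now apply Lemma~\ref{rouche} with $\chi=\sum\chi_k$, $\tau=\frac12$ and $\log A=O(L)$. If $\mu_n(f)<\frac12ce^{-L}$, then
\[
n\ge2N-N-O(L)=L^2/\kappa^2-O(L).
\]
This is false for $L=\kappa\sqrt n+C$ with $C$ large. So $\mu_n(f)\gtrsim e^{-\kappa\sqrt n}$.
\end{proof}

\smallskip
The slower rate under (A) is also sharp. When the $\alpha_k$ have a common value $\delta\le1$, the function in the next theorem satisfies exactly the H\"older hypothesis of~\cite{gt}.

\smallskip
\begin{theorem}\label{holder}
Let\/ $\Omega$, the exponents $\alpha_k$, and a number $\kappa'>\kappa/\sqrt2$ be given. There is an admissible $f$, equal to a polynomial plus $O(|t|^{\alpha_k})$ in the slit disk at each $w_k$, for which $E_n(f)$ is not $O(e^{-\kappa'\sqrt n})$.
\end{theorem}

\smallskip
\begin{proof}
Increasing the $\alpha_k$ slightly, we may assume that they are not integers. Let $\cal X$ be the completion of the $m$-tuples $J=(J_k)$ of Lipschitz functions with compact support in $(0,2\rho)$, in the norm
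\[
\|J\|_{\cal X}=\max_k\,\mathop{\rm ess\,sup}_t\;t^{-\alpha_k}\bigl(|J_k(t)|+t|J_k'(t)|\bigr).
\]
Put $f_J=\sum f_k$, with $f_k$ as in (\ref{split}). Then $\|f_J\|\lesssim\|J\|_{\cal X}$. With $d=\lceil\alpha_k\rceil$, the function $f_k$ differs from a polynomial by $t^d(2\pi i)^{-1}\int J_k(v)v^{-d}(v-t)^{-1}dv$. Splitting this integral at $|t|/2$ and $2|t|$ shows that the difference is $O(|t|^{\alpha_k})$ in a slit disk. So each $f_J$ is of the required kind.

Suppose that $E_n(f_J)=O(e^{-\kappa'\sqrt n})$ for every $J\in\cal X$. By Baire's theorem, the bound holds with a uniform constant on some ball. We may take its center $J^0$ to have compact support. Then $f_{J^0}$ is analytic on $\overline\Omega$ and is within $e^{-\kappa'\sqrt n}$ of a polynomial of degree $O(\sqrt n)$. Subtracting this polynomial and using $\sqrt{n+O(\sqrt n)}=\sqrt n+O(1)$, we get
\begin{equation}
E_n(f_J)\le C\|J\|_{\cal X}\,e^{-\kappa'\sqrt n}\qquad\hbox{for all $J$ and $n$}.
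\label{baire}
\end{equation}

Now take $J$ from case (C) at each corner, with $\nu=-1$ and $n_k$ from (\ref{alloc}). Since $\cos2\theta$ vanishes at $s_0$ and $s_1$, we have $J\in\cal X$ and $\|J\|_{\cal X}=O(L)$. The proof of Theorem~\ref{order} applies to $f_J$ uniformly in $L$, but now $r_k=0$, so $M$ has only $O(L)$ poles. It gives $E_n(f_J)\gtrsim e^{-L}$ for some $n=2L^2/\kappa^2-O(L)$. As $L\to\infty$, this contradicts (\ref{baire}).
\end{proof}

\section{Laplace problems on polygons}
For the Dirichlet problem on a polygon, hypothesis (B) does not have to be assumed. It follows from the reflection principle. The argument is a simple case of the classical analysis of corner singularities~\cite{wasow}.

\smallskip
\begin{theorem}\label{laplace}
Let\/ $\Omega$ be a polygon, let $h$ be continuous on $\Gamma$ and real-analytic on each closed side, and let $u=\Re f$ solve $(\ref{dirichlet})$. Then $f$ is admissible. At each corner, either $f$ is analytic or {\rm(B)} holds with $\alpha_k=\ell_k/\beta_k$ for some integer $\ell_k\ge1$. If at least one corner is singular, then
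\[
\inf_{\deg r\le n}\|u-\Re r\|\asymp e^{-\kappa\sqrt n},\qquad
\kappa=\pi\sqrt2\,\Bigl(\sum_k\frac{\beta_k}{\ell_k(2-\beta_k)}\Bigr)^{-1/2},
\]
where the sum is over the singular corners. This order is attained with the poles $(\ref{tapered})$.
\end{theorem}

\smallskip
\begin{proof}
By reflection, $f$ is analytic across the open sides. Put a corner at $0$, with sides on $\arg z=0$ and $\arg z=\beta\pi$. Let $h_1,h_2$ be the data on these sides as power series in the distance from $0$. The reflections
\[
f(z)=2h_1(z)-\overline{f(\bar z)},\qquad f(z)=2h_2(e^{-i\beta\pi}z)-\overline{f(e^{2i\beta\pi}\bar z)}
\]
continue $f$ to all arguments on the Riemann surface of $\log z$, for $|z|$ less than a fixed radius. They also show that $\Re f\to h(0)$ as $z\to0$, uniformly in any bounded range of arguments. By the gradient estimate for harmonic functions, $zf'(z)\to0$ in the same sense. Hence the jump $J(z)=f(z)-f(e^{2\pi i}z)$ tends to $0$.

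Combining the two reflections gives
\[
f(e^{2i\beta\pi}z)-f(z)=2h_2(e^{i\beta\pi}z)-2h_1(z).
\]
The right side is single-valued, so $J(e^{2i\beta\pi}z)=J(z)$. Thus $J$ is an analytic function of $z^{1/\beta}$ vanishing at $0$. Either $J\equiv0$, or $J\sim bz^{\ell/\beta}$ with $b\ne0$ and $\ell\ge1$.

The Cauchy integral $f_k$ of such a jump is bounded in a slit disk. The difference $f-f_k$ is single-valued and $o(\log(1/|z|))$, so it is analytic at $0$. Therefore $f$ is admissible, and Theorems~\ref{upper} and~\ref{order} apply.
\end{proof}

\section{The asymptotic constant}
Theorem~\ref{order} determines the error up to a bounded factor, whereas (\ref{stahl}) determines it up to a factor tending to $1$. In this section we close that gap for $z^\alpha$, and then show that it cannot be closed in general.

More care is needed than before, since adding $\sqrt n$ poles changes $e^{-\kappa\sqrt n}$ by a constant factor. We may waste only $o(\sqrt n)$ poles, and so the polynomial term has to be replaced by something optimal.

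\smallskip
\begin{theorem}\label{limit}
Let\/ $\Omega$ be a bounded Jordan domain whose boundary near $0$ consists of two analytic arcs meeting at $0$ with exterior angle $\gamma\pi$, $0<\gamma<2$. Let\/ $\Phi$ map $D$ conformally onto $|\zeta|>1$ with $\Phi(\infty)=\infty$ and $\Phi(0)=1$, and put
\[
\Lambda=4^\gamma\lim_{z\to0}\frac{|z|}{|\Phi(z)-1|^\gamma}.
\]
Then for every noninteger $\alpha>0$ and every branch $f$ of $z^\alpha$ in $\Omega$,
\[
\lim_{n\to\infty}e^{\pi\sqrt{2\alpha\gamma n}}\,E_n(f)=2|\sin\pi\alpha|\,\Lambda^\alpha .
\]
The same holds with $\mu_n$ in place of $E_n$.
\end{theorem}

\smallskip
\begin{proof}
{\em 1. A strip coordinate.} Write $a=\alpha\gamma$, $s=x+iy$, and
\[
Z(s)=\Phi^{-1}(\coth^2(s/2)),\qquad|y|\le\pi/2.
\]
This function is even, with a double pole at $0$. It maps the real axis onto a cut from $0$ to $\infty$ in $D$, and $0<y<\pi/2$ conformally onto the rest of $D$. The line $y=\pi/2$, with $x$ increasing, traces $\Gamma\setminus\{0\}$ positively. We continue $f$ to the complement of the cut.

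By Warschawski's theorem, $Z(s)\sim c_0e^{-\gamma s}$ as $x\to+\infty$, with $|c_0|=\Lambda$. By Schwarz reflection, there are $x_1$ and a small $\eta>0$ such that $Z$ extends to $|x|\ge x_1-1$, $|y|\le\pi/2+2\eta$, with the same asymptotics. The two added pieces with $y>\pi/2$ are mapped univalently onto disjoint parts of $\Omega$.

{\em 2. A phase function.} For large $L$ let
\[
X=L/a,\quad T=L^{1/5},\quad\omega(x)=\max(L-a|x|,0),\quad K(s)=\frac{\sech(s/T)}{\pi T}.
\]
For a constant $B\ge0$, define an odd function $\theta$ on $|y|\le2$ by
\[
\pi\theta'=\omega*K+BT^2K,\qquad\theta(0)=0.
\]
Since $K(s)=K(x)(1+O(1/T))$, we have $\theta'(s)=\theta'(x)(1+O(1/T))$. So $\theta$ is univalent, $\Im\theta\asymp y\theta'(x)$ for $y>0$, and $\theta\to\pm\theta_\infty$ as $x\to\pm\infty$, where $\theta_\infty=L^2/(2\pi a)+BT^2/(2\pi)$. As $\omega''$ consists of three point masses, $\theta'''=O(1/T)$, and hence
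\begin{equation}
\Im\theta(s)=y\theta'(x)+O(1/T).
\label{imtheta}
\end{equation}
Put $d(x)=(|\cdot|*K)(x)-|x|=2\int_{|x|}^\infty(v-|x|)K(v)\,dv\asymp Te^{-|x|/T}$. Then
\begin{equation}
\pi\theta'(x)=\omega(x)-a\,d(x)+\tfrac a2\bigl(d(x-X)+d(x+X)\bigr)+BT^2K(x).
\label{freq}
\end{equation}
The definition as a convolution also shows that $\theta'(x)\gtrsim T$ for $|x|\le X+T$, and that $|\theta_\infty-\theta(s)|\lesssim T\theta'(x)$ for $x\ge X$. Given a large integer $N$, we choose $L$ so that $\theta_\infty+\alpha\pi/2-\pi/4=N\pi$. Then
\begin{equation}
L=\pi\sqrt{2aN}+o(1).
\label{LN}
\end{equation}

{\em 3. A meromorphic approximant.} Let $\BJ_{\pm\alpha}$ be the Bessel functions, and for $y>0$ define
\begin{equation}
M=e^{-i\pi\alpha}f(Z(s))\,\frac{\BJ_\alpha(\theta(s))}{\BJ_{-\alpha}(\theta(s))}.
\label{bessel}
\end{equation}
The ratio is $\theta^{2\alpha}$ times an even meromorphic function of $\theta$. The function $Z\theta^2$ is even, analytic and nonzero in $|y|<\pi/2$, so its $\alpha$th power is even and analytic too. Thus $M$ continues to an even meromorphic function of $s$, that is, to a meromorphic function in $D$, finite at $\infty$.

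We use standard facts from~\cite[\S\S10.4, 10.17, 10.21]{dlmf}. The function $\theta^\alpha\BJ_{-\alpha}(\theta)$ has finitely many nonreal zeros, and $Y/\pi+O(1)$ zeros in $(0,Y)$. So $M$ has $N+O(1)$ poles in $D$. The error is $R=f-M=fG(\theta)$, where for large $\theta$ in the first quadrant
\[
G(\theta)=i\sin\pi\alpha\,\frac{H_\alpha^{(1)}(\theta)}{\BJ_{-\alpha}(\theta)}
=i\sin\pi\alpha\,\frac{e^{i(\theta-\alpha\pi/2-\pi/4)}(1+O(1/|\theta|))}{\cos(\theta+\alpha\pi/2-\pi/4)+O(e^{\Im\theta}/|\theta|)}.
\]
Here $H^{(1)}_\alpha$ is the Hankel function. The second quadrant is covered by $G(-\bar\theta)=\overline{G(\theta)}$.

Let $1\le y\le2$, so that $|\theta|\gtrsim L$. If $|x|\le X+T$, then $\Im\theta\gtrsim T$ and $G=(2\sin\pi\alpha+o(1))e^{2i\theta}$. If $x\ge X+T$, then either $\Im\theta\gtrsim1/T$ or $|\theta-\theta_\infty|\le\frac12$. In both events the cosine has modulus at least $ce^{\Im\theta}/T$, so $G=O(T)$. With (\ref{imtheta}), we conclude that wherever $y\ge1$ and $Z$ is defined,
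\begin{equation}
|R|=\begin{cases}(2|\sin\pi\alpha|+o(1))\,|Z|^\alpha e^{-2y\theta'(x)},&|x|\le X+T,\\
O(Te^{-a|x|}),&|x|\ge X+T.\end{cases}
\label{err}
\end{equation}
Here $|Z|^\alpha e^{a|x|}\asymp1$, and this quantity tends to $\Lambda^\alpha$ as $|x|\to\infty$. The choice of $\theta_\infty$ also gives $M\to0$ as $|x|\to\infty$, so $M$ is continuous up to $\Gamma$. Put $\varepsilon=2|\sin\pi\alpha|\Lambda^\alpha e^{-L}$.

{\em 4. The upper bound.} Fix $B$ so large that (\ref{freq}) gives
\[
\pi\theta'(x)\ge L-a|x|+cTe^{-|x|/T}.
\]
Applying (\ref{err}) separately for $|x|\le T$, $T\le|x|\le X+T$ and $|x|\ge X+T$, we find $|R|\le(1+o(1))\varepsilon$ on $\Gamma$.

Let $r$ be $M(\infty)$ plus the principal parts of $M$ at its poles in $D$. Consider the path that follows $y=\pi/2-1/L$ for $|x|\le x_1$ and $y=\pi/2+\eta$ for $|x|\ge x_1$, with two vertical links. Its image under $Z$, together with $0$, is a Jordan curve $\Sigma$. Let $V$ be the exterior of $\Sigma$. Then $M-r$ is analytic in $V$ and vanishes at $\infty$, while $f-r$ is analytic inside $\Sigma$. So for $z\in\Gamma\setminus\Sigma$,
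\[
f(z)-r(z)=1_V(z)R(z)+\frac1{2\pi i}\int_\Sigma\frac{R(t)}{t-z}\,dt.
\]

On the path, $|R|\lesssim e^{-L-cT}$ for $|x|\le X+T$. For $|x|\le x_1$ this comes from the term $cTe^{-|x|/T}$, because $\theta'=O(L)$. For $|x|\ge x_1$ it comes from the extra factor $e^{-2\eta\theta'(x)}$. Beyond $X+T$ we have $|R|\lesssim Te^{-a|x|}$. Koebe's theorem gives $|Z'(s)|/|Z(s)-z|=O(L)$ on the horizontal parts. The same is true on the vertical links, after an indentation of radius $1/(2L)$ if $z$ is near a crossing point. The integral is therefore $O(L^2e^{-L-cT})=o(\varepsilon)$.

Thus $\|f-r\|\le(1+o(1))\varepsilon$ with $\deg r=N+O(1)$. By (\ref{LN}), the upper limit in the theorem is at most $2|\sin\pi\alpha|\Lambda^\alpha$.

{\em 5. The lower bound.} Now take $B=0$. For $|x|\le X-T^2$, (\ref{freq}) gives
\[
\pi\theta'(x)=L-a|x|-a\,d(x)+o(1).
\]
Since $d>0$, and $d\gtrsim T$ for $|x|\le T$, it follows from (\ref{err}) that $|R|\ge(1-o(1))\varepsilon$ on this part of $\Gamma$. There $\arg R=2\Re\theta+O(1)$. On all of $\Gamma$ we have $|R|\le e^{CT}\varepsilon$.

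Let $\chi$ be $1$ minus a bump at the corner of width $Ce^{T^2-X}$. For large $C$ it is supported in $|x|\le X-T^2$, and it varies only where $|x|=X-T^2-O(1)$. By (\ref{freq}), $\Re\theta=\pm(\theta_\infty-O(T^4))$ there. Hence $W(\chi,R)=2N-O(T^4)$.

Fix $\tau\in(0,\frac12)$. By Lemma~\ref{rouche}, the inequality $\mu_n(f)<(1-2\tau)\varepsilon$ forces $n\ge N-O(T^4)$, and $T^4\asymp N^{2/5}$. So for $N=n+\lceil n^{9/20}\rceil$ and large $n$, we must have $\mu_n(f)\ge(1-2\tau)\varepsilon$. By (\ref{LN}), $L=\pi\sqrt{2an}+o(1)$. Since $\tau$ is arbitrary and $\mu_n\le E_n$, the theorem follows.
\end{proof}

\smallskip
One would like a limit of this kind under the hypotheses of Theorem~\ref{order} or Theorem~\ref{laplace}. The next result shows that there is none, so that those theorems are as precise as their hypotheses allow. The reason is that the smooth part of $f$ may itself need on the order of $\sqrt n$ poles, and may need them irregularly.

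\smallskip
\begin{theorem}\label{nolimit}
Let\/ $\Omega$ be a polygon and let $f$ be admissible and satisfy {\rm(B)}. There is a function $g$, analytic in a neighborhood of\/ $\overline\Omega$, such that neither $e^{\kappa\sqrt n}E_n(f+g)$ nor $e^{\kappa\sqrt n}H_n(f+g)$ converges.
\end{theorem}

\smallskip
\begin{proof}
Choose $z_0$ in the interior of a side, away from the slits, and a small $\delta>0$. Let $z_1$ be the point at distance $\delta$ from $z_0$ on the outer normal, and let $U_0$ be the disk $|z-z_0|\le4\delta$. For small $b>0$ put
\[
g=\sum_{j\ge1}v_j,\qquad v_j=\Bigl(\frac{\delta e^{-b}}{z-z_1}\Bigr)^{j!}.
\]
Then $\|v_j\|=e^{-bj!}$, and $g$ is analytic in a neighborhood of $\overline\Omega$.

For $n=j\,(j!)^2$ we have $E_{n+j!}(f+g)\le E_n(f)+O(e^{-b(j+1)!})$. The last term is $o(e^{-\kappa\sqrt n})$, and $\sqrt{n+j!}-\sqrt n\to0$. So $\liminf e^{\kappa\sqrt n}E_n(f+g)$ is bounded independently of $b$.

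Next take $L=3b\,j!$ in the proof of Theorem~\ref{order}. We add $U_0$ to the disks on which $p$ is chosen, so that $|f-M|\le e^{-2L}$ there. Approximate $f+g$ by $M+\sum_{i<j}v_i$, which has $N+O(L)+o(L)$ poles. The error is $f-M+v_j+o(e^{-2L})$. On the disks $U_1,\dots,U_m$ we have $|v_j|\le3^{-j!}\le e^{-2L}$, so (\ref{circular}) still holds for this error.

On the segment $|z-z_0|\le\delta\sqrt b$ of $\Gamma$ we have $|v_j|\ge e^{-L/2}$, so $v_j$ dominates the error. Its argument increases along the segment at a rate comparable to $j!/\delta$. Adding to $\chi$ a bump of width comparable to $\sqrt b$ supported there increases $W$ by at least $c\sqrt b\,j!-O(1)$, which is a multiple of $L/\sqrt b$. Lemma~\ref{rouche} now gives
\[
\mu_n(f+g)\ge ce^{-L}\qquad\hbox{for}\quad n\le L^2/\kappa^2+(cb^{-1/2}-C)L
\]
when $j$ is large, with $c$ and $C$ independent of $b$. Hence $\limsup e^{\kappa\sqrt n}\mu_n(f+g)$ tends to $\infty$ as $b\to0$. Since $\mu_n\le CH_n\le CE_n$, any sufficiently small $b$ will do.
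\end{proof}

\section{Examples}
We now evaluate the constants in some familiar cases.

{\em The L-shaped region.} There are five corners with $\beta_k=1/2$ and one with $\beta_k=3/2$. If every $\ell_k$ equals $1$ in Theorem~\ref{laplace}, then
\[
\kappa=\pi\sqrt{3/7}\approx2.06.
\]
Theorem~\ref{upper} gives the reentrant corner nine times as many poles as each of the others, where the rule of thumb in~\cite{gt} is three times. At all six corners $\sigma_k=\pi\sqrt{3/2}\approx3.85$, close to the empirical value $4$ explained in~\cite{hht}. For comparison, the bound of~\cite[Thm.~1.3]{xy} uses the same number of poles at every corner. Its formula, with the exponent and angle of the reentrant corner, gives the constant $\pi/3\approx1.05$ in terms of the total degree.

{\em The disk.} For $(1-z)^\alpha$ on the unit disk, $\gamma=1$ and $\Lambda=4$. So
\[
E_n\sim2^{2\alpha+1}|\sin\pi\alpha|\,e^{-\pi\sqrt{2\alpha n}},
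\]
and in particular $E_n(\sqrt{1-z}\,)\sim4e^{-\pi\sqrt n}$.

{\em Sectors.} Let $\Omega$ be the sector $|z|<1$, $|\arg z|<\beta\pi/2$, and put $\lambda=\gamma/2=1-\beta/2$. The function $\log Z$ is a Schwarz--Christoffel map of a half-strip onto a channel with a step, and $(Z'/Z)^2=\gamma^2+4/\sinh^2s$. On $y=\pi/2$, the circular arc ends at the point $x_0$ with $\cosh x_0=1/\lambda$. Therefore
\[
\log\Lambda=\lim_{x\to\infty}\Bigl(2\lambda x-2\int_{x_0}^x\sqrt{\lambda^2-\sech^2v}\;dv\Bigr).
\]
The integral is elementary, and we obtain
\[
E_n(z^\alpha)\sim2|\sin\pi\alpha|\left(\frac{(1+\lambda)^{1+\lambda}}{\lambda^{2\lambda}(1-\lambda)^{1-\lambda}}\right)^{\!\alpha}e^{-\pi\sqrt{2(2-\beta)\alpha n}}.
\]
On the half-disk, $\Lambda=3\sqrt3$. As $\beta\to0$, $\Lambda\to4$ and the expression tends to one half of (\ref{stahl}). A factor of $2$ is to be expected, since on an interval the errors belonging to the two sides are superposed.

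\section{Discussion}
The upper bounds in this paper build on a line of work that goes back to Stenger's rational approximations by quadrature~\cite{stenger}. The decomposition (\ref{split}) and the poles (\ref{tapered}) come from~\cite{gt}, and the benefit of tapering was explained by Trefethen, Nakatsukasa, and Weideman~\cite{tnw}. Herremans, Huybrechs, and Trefethen~\cite{hht} introduced the quadratic substitution behind (\ref{chart}), observed that a polynomial of degree $O(\sqrt n)$ suffices, and conjectured the rate for $z^\alpha$ at one corner together with the value of $\sigma$. That upper bound was proved by Xiang and Yang~\cite{xy} and by Xiang, Xiang, Yang, and Zhong~\cite{xxyz}, who also treat domains with several corners and optimize over $\sigma$. Xue and Zhang~\cite{xz} found the exact asymptotic error of one explicit tapered sequence on a sector, and they point out that they do not prove a matching minimax lower bound. Case (B) of Lemma~\ref{corner}(i) is thus an extension of known results to general jumps and curved sides. Theorems~\ref{order} and~\ref{limit} supply the missing lower bound and the minimax constant.

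Lower bounds have a separate history. For Markov functions on a disk or an interval, two-sided root-exponential estimates are due to Andersson~\cite{andersson} and Pekarskii~\cite{pek}. On the disk, $\mu_n$ is a singular value of a Hankel operator~\cite{aak}, and root-exponential decay of the eigenvalues of positive Hankel matrices was studied by Widom~\cite{widom}. These results rest on positivity, which is not available for a general function with several corners. The additivity of $\kappa^{-2}$ over the corners resembles the localization principle of Pushnitski and Yafaev~\cite{py} for singular values with power-law decay. Our own argument develops the winding number bound for nearly circular error curves~\cite{circ}. The use of Bessel functions at an algebraic endpoint, as in (\ref{bessel}), is borrowed from the asymptotic theory of orthogonal polynomials~\cite{kmvv}.

Two questions about constants remain open here. We have not found the limit of $e^{\kappa\sqrt n}H_n(z^\alpha)$, or shown that it exists. Nor have we treated the limit for algebraic functions with several singular corners, where the single cut in Theorem~\ref{limit} would presumably be replaced by a system of cuts of minimal capacity. Our theorems also concern the existence of approximants, and say nothing about the conditioning of the least-squares problems used to compute them.

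For computation, the conclusion is simple. On a polygon, once the poles (\ref{tapered}) are shared among the corners in proportion to $1/(\alpha_k\gamma_k)$, no nonlinear optimization of their positions can reduce the error by more than a bounded factor.

\end{document}
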